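# First-passage percolation has no upper critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that passage times in first-passage percolation on $\mathbb Z^d$ fluctuate by at least a positive power of the distance, in every dimension and every direction. The result covers exponential and uniform weights and needs no assumption on the limit shape. We also prove exponential concentration on the scale of the standard deviation, and show that the non-random fluctuation has the same order as the standard deviation.

## 1. Results

Put i.i.d. weights $\tau_e\ge0$ on the edges of $\mathbb Z^d$, $d\ge2$. Let $T(\pi)$ be the total weight of a path $\pi$, and $T(x,y)$ the minimum over paths from $x$ to $y$. Write $|x|$ for the $\ell^1$ norm, and set
$$h(x)=\mathbb E\,T(0,x),\qquad g(x)=\lim_{n\to\infty} h(nx)/n,\qquad \sigma(x)^2=\operatorname{Var}T(0,x).$$
We assume throughout:

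**(A)** The law of $\tau_e$ has no atoms. It is the law of $\varphi(Z)$, where $Z$ is a standard Gaussian vector and $\varphi\geq0$ is such that $\varphi(y)-\frac\kappa2|y|_2^2$ is concave for some $\kappa>0$.

Examples are the exponential law, with $\varphi(y)=(y_1^2+y_2^2)/2$, and the uniform law on any $[a,b]\subset[0,\infty)$. More generally, (A) holds for any positive Lipschitz density on $[a,b]$, since the monotone transport from the Gaussian then has a Lipschitz derivative.

**Theorem 1.** *There are $\eta,c>0$ such that, for all $x\in\mathbb Z^d$ with $|x|$ large,*
$$\sigma(x)\ge c|x|^\eta,\qquad \sup_{a\in\mathbb R}\mathbb P\big(|T(0,x)-a|\le c|x|^\eta\big)\le1-c .$$

**Theorem 2.** *There are $\eta,c,C>0$ such that the following hold for $|x|$ large, $t>0$ and integers $n\ge1$.*

*(a) $\mathbb P\big(|T(0,x)-g(x)|\ge t\sigma(x)\big)\le Ce^{-ct}$.*

*(b) $c\,\sigma(x)\le h(x)-g(x)\le C\sigma(x)$.*

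*(c) $\liminf_{|y|\to\infty}\mathbb P\big(T(0,y)\le g(y)-t\sigma(y)\big)>0$.*

*(d) $\sigma(nx)\ge cn^\eta\sigma(x)$.*

*(e) With probability at least $1-Ce^{-ct}$, the geodesic from $0$ to $x$ lies in*
$$t\cdot\{y:\ g(x+y)+g(x-y)\le2g(x)+\sigma(x)\}.$$

Alexander [1] asks whether there is a finite dimension above which the fluctuation exponent $\chi$ vanishes, a question on which physicists disagree. He also asks whether passage times have exponential tails on the scale $\sigma$. Under (A), the answers are no and yes. Parts (b) and (c) give his moderate-gap, downward-deviation and unbounded-concentration properties. We do not prove that $\log\sigma(x)/\log|x|$ converges, and our $\eta$ is small.

### Previous results

For $d\ge3$, the best known lower bound on the variance was a constant, due to Kesten [15]. It was not known whether the centred passage times are tight.

For $d=2$, Newman and Piza [17] and Pemantle and Peres [18] proved a logarithmic lower bound; see also [9, 11]. Newman and Piza also obtained $\chi\ge1/8$ in planar directions of curvature. Some hypothesis on the law is needed, since a large atom at the bottom of the support can give bounded fluctuations in some directions [20].

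For $h-g$, the best lower bounds valid in all directions were a constant (Nakajima [16]) and, for a class of planar models, $\sqrt{\log|x|}$ (Haßler [13]).

Results like Theorem 2 were obtained conditionally for isotropic models by Alexander [3], and for planar rotationally invariant models by Basu, Sidoravicius and Sly [6]. Power-saving upper bounds for rotationally invariant models are proved in [4].

### Idea of the proof

Let $g_\lambda$ be the time constant under the exponential tilt $e^{-\lambda T}$. We show that halving $\lambda$ decreases $g-g_\lambda$ by at most a bounded factor.

Suppose instead that it drops at a huge rate $e^{K}$ per halving, for $m$ halvings. Consider an optimal path crossing $N\approx e^{(m-1)K}$ slabs. Its running passage time, centred and measured in units of $K/\lambda$, then stays bounded.

A bounded sequence has at most $N^{1/2+o(1)}$ *jumps*, meaning places where its left and right maxima disagree on many scales. But a local modification of probability $e^{-CK}$, with $C$ independent of $m$, creates a jump in any prescribed slab. This is a contradiction for large $m$. The BK inequality ensures that the modification leaves the rest of the optimal path unchanged.

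Several ingredients have precedents. Lemma 3 adapts a Gaussian convexity inequality of Chen [10]. Proposition 6 adapts Alexander's convex hull method [2], with a curve-splitting step in the spirit of Burago [8]. Chaining and the selection of regular scales are used in [3, 6]. The jump count was suggested by the conflict between insertion tolerance and rigidity for point processes [12].

## 2. Preliminaries

Constants depend only on $d$ and the weight law unless we say otherwise. We write $[y]$ for a lattice point nearest to $y$. Paths are self-avoiding; after concatenating paths we erase loops, which can only reduce the weight.

For a linear functional $\ell$, the *loss* of a path $\pi$ from $x$ to $y$ is
$$L_\ell(\pi)=T(\pi)-\ell(y-x).$$
We write $L_\ell(x,y)$ and $L_\ell(Q,Q')$ for the minimal loss between points or between sets.

We use the following standard facts [5, 14].

- The function $g$ extends to a norm, and $g\le h$.
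- Almost surely, only finitely many paths from a given vertex have weight below any given bound. For fixed $\ell$, distinct paths from the same vertex have distinct losses.
- **Harris inequality.** Decreasing events are positively correlated.
- **BK inequality.** Consider events of the form "some path in a given family has weight at most a given path-dependent threshold". The probability that several such events occur on edge-disjoint paths is at most the product of their probabilities. After conditioning on some weights, the same holds with disjointness required only in the remaining edges. Integrating over the thresholds gives the corresponding product bound for expectations of $e^{-\mu L_\ell}$, $\mu>0$.

We also use the theorem of Stromquist and Woodall [19]: given $n$ nonatomic probability measures on $[0,1]$ and $\alpha\in[0,1]$, some union of at most $n$ intervals has measure $\alpha$ under all of them.

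### Exponential moments

For $\lambda\neq0$, let
$$f_\lambda(x)=-\lambda^{-1}\log\mathbb Ee^{-\lambda T(0,x)}.$$
This is nonincreasing in $\lambda$. For $\lambda>0$ it is subadditive by Harris's inequality. Hence $g_\lambda(x)=\lim f_\lambda(nx)/n$ extends to a seminorm, with $g_\lambda\le f_\lambda$ and $g_\lambda\le g$.

Let $\tau_*$ be the bottom of the support of $\tau_e$. The time constant for the weights $\tau_e-\tau_*$ is a norm, so $g(x)\ge(\tau_*+c)|x|$. Using a single path gives $g_\lambda(x)\le(\tau_*+o(1))|x|$ as $\lambda\to\infty$. We may therefore fix $\lambda_0$ with $g_{\lambda_0}\le(1-c)g$.

**Lemma 3.** *If $0<\lambda\le1/(3\kappa)$, then $f_\lambda\ge\frac12(h+f_{3\lambda})$ and $f_{-\lambda}\le2h-f_{3\lambda}$.*

*Proof.* Restrict paths to a finite box and truncate $T(0,x)$ from above. This gives a bounded function $F$ of finitely many Gaussians. The function $F-\frac\kappa2|\cdot|_2^2$ is a minimum of concave functions, so
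$$F(b+U)+F(b-U)\le2F(b)+\kappa|U|_2^2.$$
Define $F_\lambda$ as we defined $f_\lambda$, and put $F_0=\mathbb EF$.

Let $B$ be a Brownian motion. For an adapted square-integrable drift $u$, put $U=\int_0^1u$ and $H=\mathbb E\int_0^1|u|_2^2\ge\mathbb E|U|_2^2$. The Boué–Dupuis formula [7] states that
$$F_\lambda=\inf_u\Big(\mathbb EF(B_1+U)+\frac H{2\lambda}\Big),\qquad F_{-\lambda}=\sup_u\Big(\mathbb EF(B_1+U)-\frac H{2\lambda}\Big).$$
Using the drifts $2u$ and $-u$ in the formula for $F_{3\lambda}$, we get
$$\mathbb EF(B_1+U)\ge\tfrac12F_0+\tfrac12\Big(F_{3\lambda}-\frac{4H}{6\lambda}\Big)-\frac{\kappa H}2\ge\tfrac12(F_0+F_{3\lambda})-\frac H{2\lambda},$$
$$\mathbb EF(B_1+U)\le2F_0-F_{3\lambda}+\frac H{6\lambda}+\kappa H\le2F_0-F_{3\lambda}+\frac H{2\lambda}.$$
This proves both inequalities for $F$. Now let the box, and then the truncation level, tend to infinity. ∎

### Norms adapted to a direction

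Fix $x_*\in\mathbb Z^d\setminus\{0\}$ and $z=x_*/g(x_*)$. No constant below depends on $z$. For $0<\epsilon\le1$, define
$$\mathcal C(\epsilon)=\{\ell\text{ linear}:\ \ell\le g,\ \ell(z)\ge1-\epsilon\},\qquad \|y\|_{(\epsilon)}=\max_{\ell,\ell'\in\mathcal C(\epsilon)}(\ell-\ell')(y).$$

**Lemma 4.**

*(a) $\epsilon g(y)\le\|y\|_{(\epsilon)}\le2g(y)$ and $\|z\|_{(\epsilon)}=\epsilon$.*

*(b) If $\epsilon\le\epsilon'$, then $\|y\|_{(\epsilon)}\le\|y\|_{(\epsilon')}\le(\epsilon'/\epsilon)\|y\|_{(\epsilon)}$.*

*(c) If $\|y\|_{(\epsilon)}\le r\epsilon$, then $g(rz+y)=\max_{\ell\in\mathcal C(\epsilon)}\ell(rz+y)$. Hence $(g-\ell)(rz+y)\le2r\epsilon$ for all $\ell\in\mathcal C(\epsilon)$.*

*(d) The centroid $\ell^\circ$ of $\mathcal C(\epsilon)$ satisfies $(g-\ell^\circ)(y)\ge\|y\|_{(\epsilon)}/(d+1)$.*

*Proof.* Choose $\ell_z\le g$ with $\ell_z(z)=1$. The set $\mathcal C(\epsilon)$ contains $(1-\frac\epsilon2)\ell_z+\frac\epsilon2\ell$ for every $\ell\le g$. It also contains $\ell_z+\frac\epsilon{\epsilon'}(\ell-\ell_z)$ whenever $\ell\le g$, $\ell(z)\ge1-\epsilon'$ and $\epsilon'\geq\epsilon$. These inclusions give (a) and (b).

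If $\ell\le g$ and $\ell(z)=1-\epsilon'<1-\epsilon$, the second inclusion gives $(\ell-\ell_z)(y)\le r\epsilon'$. So $\ell(rz+y)\le\ell_z(rz+y)$, which proves (c).

Part (d) is Minkowski's theorem that the centroid of a convex body lies at least $1/(d+1)$ of the width from each supporting hyperplane. ∎

## 3. Estimates along a ladder of scales

Let $K$ be a large parameter, and put
$$\lambda_j=2^{-j}\lambda_0,\qquad \delta_j=1-g_{\lambda_j}(z),\qquad s_j=K/\lambda_j .$$
Then $1\ge\delta_0\ge\delta_1\ge\dots\ge0$ and $\delta_0\ge c$. A *ladder* is a finite sequence $(\epsilon_j)$ with
$$\epsilon_0=\delta_0,\qquad \max(\delta_j,e^{-K}\epsilon_{j-1})\le\epsilon_j\le\epsilon_{j-1}.$$

**Convention.** Until Section 6, constants do not depend on $K$, the ladder or the level $j$. All statements are for sufficiently large $K$, uniformly in the ladder and the level. In particular, rounding errors of size $C$ are arbitrarily small fractions of $s_j$.

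Fix a ladder. Write $\mathcal C_j=\mathcal C(\epsilon_j)$, $\|\cdot\|_j=\|\cdot\|_{(\epsilon_j)}$ and $z_j=z/\epsilon_j$, so that $\|z_j\|_j=1$. Let $B_j(a,r)$ be the lattice ball for this norm.

Choose $\ell'\le g_{\lambda_j}$ with $\ell'(z)=1-\delta_j$. Let $\ell_j$ be the average of $\ell'$ and the centroid of $\mathcal C_j$. Then $\ell_j\in\mathcal C_j$ and $\ell_j(z)>1-\epsilon_j$. Put
$$L_j=L_{\ell_j},\qquad \rho_j=h-\ell_j,\qquad \mu_j=\theta\lambda_j=\theta K/s_j,\qquad \theta=\tfrac19\min\{1,(\kappa\lambda_0)^{-1}\}.$$
The mean loss $\rho_j$ is subadditive and at most $C|\cdot|$.

Lemma 3 gives $f_{3\mu_j}\ge\frac12(h+\ell')\ge\ell_j$. Applying Lemma 3 again gives
$$\mathbb Ee^{-\mu_jL_j(0,y)}\le e^{-\mu_j\rho_j(y)/2},\qquad \mathbb Ee^{\mu_jL_j(0,y)}\le e^{2\mu_j\rho_j(y)}.\tag{1}$$
By Lemma 4(d),
$$\rho_j(y)\ge\|y\|_j/(2d+2).\tag{2}$$

For $j\ge1$, let $\mathcal N_j\subset\mathbb Z^d$ be a maximal $s_j$-separated set for $\|\cdot\|_j$. For any $a\in\mathbb Z^d$, call $Q_j(a)=B_j(a,s_j)$ a *cell*. Put $\mathcal N_0=\mathbb Z^d$ and $Q_0(a)=\{a\}$. The cells centred in $\mathcal N_j$ cover $\mathbb Z^d$. Volume comparison and Lemma 4(a),(b) give
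$$|\mathcal N_i\cap B_j(a,rs_j)|\le r^de^{3dK(j-i+1)}\qquad(0\le i\le j,\ r\ge1).\tag{3}$$

Let $w_j=[4\sum_{i=1}^js_iz_i]$. Then $w_0=0$ and $\|w_j\|_j\le10s_j$.

We will prove, for a suitable constant $A$, that
$$y\in\mathbb Z^d,\quad u\ge s_j,\quad\|y-2uz_j\|_j\le u\quad\Longrightarrow\quad\rho_j(y)\le Au.\tag{M$_j$}$$

**Lemma 5 (entering and leaving a cell).** *Assume $(\mathrm M_i)$ for $1\le i\le j$. There is $A'=8A+C$, with $C$ independent of $A$, such that the following holds for each $a\in\mathbb Z^d$ and $\ell\in\mathcal C_j$. With probability at least $1-e^{-K}$,*
$$L_\ell(a-w_j,x)\le A's_j\quad\text{and}\quad L_\ell(x,a+w_j)\le A's_j\qquad\text{for all }x\in Q_j(a).$$
*Each of these losses also has mean at most $A's_j$. For all $a,a'$ and real $u$,*
$$\mathbb P\big(L_\ell(Q_j(a),Q_j(a'))\le u\big)\le2\,\mathbb P\big(L_\ell(0,a'-a+2w_j)\le u+2A's_j\big).\tag{4}$$
*For $j=0$, all of this holds with $0$ in place of $A'$.*

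*Proof.* The case $j=0$ is trivial. For $x\in Q_j(a)$, put $x_j=a$, and for $i<j$ choose $x_i\in\mathcal N_i$ with $x\in Q_i(x_i)$. Travel from $a-w_j$ to $x$ through the points $x_i-w_i$, and from $x$ to $a+w_j$ through the points $x_i+w_i$.

A step at level $i$ has displacement $y=w_i-w_{i-1}\pm(x_i-x_{i-1})$, and $\|y-4s_iz_i\|_i\le2s_i$. Hence $\rho_i(y)\le2As_i$. Since $\ell\in\mathcal C_i$, also $|(\ell-\ell_i)(y)|\le6s_i$. Summing over $i$ gives the bound on the means.

By (3), there are at most $e^{CK(j-i+1)}$ possible steps at level $i$. By (1) and a union bound, with probability at least $1-e^{-K}$ all steps satisfy
$$L_i\le4As_i+C(j-i+1)s_i.$$
Summing over $i$ gives the uniform bound. Finally, (4) follows from Harris's inequality. ∎

**Proposition 6.** *There is a constant $A$ such that $(\mathrm M_j)$ holds at every level.*

*Proof.* Let $p$ be a large integer. Constants in this proof do not depend on $p$. The argument will produce $A=Cp^2$, so we may assume $A'2^{-p}\le1$.

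We induct on $j$, dropping the index $j$ from $s,\mu,\rho,L$ and the norm. Use cells of level $i=\max(j-p,0)$, and put
$$w=w_i,\qquad \tilde\rho(y)=\rho(y+4w),\qquad t=p^2s.$$
Then $\|w\|\le10\cdot2^{-p}s$, and Lemma 5 applies at level $i$ with $s$ in place of $A's_i$. In particular, $\tilde\rho(0)\le4s$.

For $x\in Q=Q_i(a)$ and $x'\in Q'=Q_i(a')$, subadditivity gives $\tilde\rho(x'-x)\le\rho(a'-a+2w)+2s$. Thus (1) and (4) give
$$\mathbb Ee^{-\mu L(Q,Q')}\le e^{CK-\mu\tilde\rho(x'-x)/2}.\tag{5}$$

Call a path *tame* if the displacement of each subpath has $\tilde\rho\le t$. Let $\mathcal T$ be the set of displacements of tame paths. It contains $0$ and the unit lattice vectors. By (2), it lies in $B_j(0,Ct)$.

*Step 1. If $y'\in\mathbb Z^d$ and $(g-\ell_j)(y')\le4u$, then $y'\in(64u/t)\operatorname{conv}\mathcal T$.*

Cut the geodesic $\Gamma$ from $0$ to $My'$ successively into $n(\Gamma)$ shortest non-tame pieces and a tame remainder. Each non-tame piece is a tame path followed by one edge. So $My'$ is a sum of $2n(\Gamma)+1$ elements of $\mathcal T$.

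Each non-tame piece also has a final segment with $\tilde\rho>t$. Cut at the beginnings of these segments too. When $n(\Gamma)=n$, we obtain $2n+1$ edge-disjoint paths. All have displacement of norm at most $Ct$, and the $n$ even-numbered ones have $\tilde\rho>t$.

Record cells containing their endpoints. By (3), there are at most $e^{CpK}$ choices for each successive cell. BK and (5) give
$$\mathbb E\big[e^{-\mu L(\Gamma)};\,n(\Gamma)=n\big]\le e^{CpK(2n+1)-\mu tn/2}\le e^{CpK-\mu tn/4},$$
because $\mu t=\theta p^2K$ and $p$ is large.

It follows that $\mathbb E\exp(-\mu L(\Gamma)+\mu t\,n(\Gamma)/8)$ is bounded in $M$. By Jensen's inequality,
$$\limsup_{M\to\infty}\frac{\mathbb E\,n(\Gamma)}M\le\frac8t\lim_{M\to\infty}\frac{\rho(My')}M\le\frac{32u}t.$$
This proves the claim.

*Step 2. Such a $y'$ is a sum of exactly $n_0=\lceil64u/t+C\rceil$ elements of $\mathcal T$.*

By Carathéodory's theorem, $y'=\sum_{r=0}^d\alpha_ry_r$ with $y_r\in\mathcal T$, $\alpha_r\ge0$ and $\sum\alpha_r\le64u/t$. Use $\lfloor\alpha_r\rfloor$ copies of each $y_r$.

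For the fractional part, parametrize a tame path with displacement $y_r$ linearly. Apply Stromquist–Woodall to the measures recording the time spent moving in each of the $2d$ lattice directions. This gives at most $2d$ arcs whose displacements sum to $(\alpha_r-\lfloor\alpha_r\rfloor)y_r$.

Round the ends of these arcs to vertices. The resulting subpaths are tame. The total rounding error is a lattice vector of bounded length, hence a sum of boundedly many unit vectors. Pad with zeros to reach $n_0$ terms.

*Step 3. Conclusion.* Let $y,u$ be as in $(\mathrm M_j)$, and put $y'=y-4n_0w$. For large $p$, we have $\|4n_0w\|\le C2^{-p}u\le u$. So Lemma 4(c) gives $(g-\ell_j)(y')\le4u$.

By Step 2, $y$ is a sum of $n_0$ elements of $\mathcal T+4w$. Therefore $\rho(y)\le n_0t\le Cp^2u$. ∎

From now on, $A$ and $A'$ are fixed constants. Put $c_1=1/(8d+8)$.

**Lemma 7 (uniform lower bound).** *Let $a\in\mathbb Z^d$, $r\ge1$ and $u\in\mathbb R$. Outside an event of probability at most $r^de^{CK-\theta Ku}$,*
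$$\min\{L_j(x,y),L_j(y,x)\}>c_1\|y-x\|_j-us_j\qquad\text{for all }x\in B_j(a,rs_j),\ y\in\mathbb Z^d.$$
*When this holds, any path $\pi$ with both endpoints in the ball stays within $\|\cdot\|_j$-distance $(L_j(\pi)+2us_j)/c_1$ of its starting point.*

*Proof.* Take two cells $Q,Q'$ whose centres are at distance $Rs_j$. A violation from $Q$ to $Q'$ implies $L_j(Q,Q')\le(c_1(R+2)-u)s_j$. By (4), (1) and (2), this has probability at most
$$\exp(CK-\theta Ku-\theta c_1KR).$$
Sum over pairs of cells using (3). For the last assertion, split $\pi$ at any vertex. ∎

## 4. Shortcuts

At a level where the ladder touches the sequence $(\delta_j)$, paths of negative loss in direction $z$ are not too rare.

**Proposition 8.** *Suppose $\epsilon_k=\delta_k$. There is $u_*\in[s_k,Cs_k]$ with the following property. For each lattice point $y$ with $\|y-u_*z_k\|_k\le s_k$, with probability at least $e^{-CK}$ some path from $0$ to $y$ inside $B_k(0,Cs_k)$ has $L_k\le-s_k$.*

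*Proof.* Drop the index $k$ from $s,\lambda,L,w,Q$ and the norm. Since $\ell_k(z)>g_\lambda(z)$, we have $\mathbb Ee^{-\lambda L(0,Mx_*)}\ge1$ for large $M$.

Let $R$ be a large integer. Until it is fixed, constants do not depend on $R$. Cut the geodesic from $0$ to $Mx_*$ into pieces, ending a piece as soon as its displacement has norm at least $Rs$ or its loss is at most $-Rs$. The last piece may be incomplete. There are $n\ge2$ pieces when $M$ is large.

Record cells $Q(x_0),\dots,Q(x_n)$ containing the cut points, with $x_0=0$, $x_n=Mx_*$ and the other centres in $\mathcal N_k$. Also record the integers
$$a_i=\lceil-L(\text{piece }i)/s\rceil\le2R.$$
For each possible list of data, define
$$I_i=-\log\mathbb P\big(L(Q(x_{i-1}),Q(x_i))\le-(a_i-1)s\big)\ge0.$$

By BK, $\sum\prod_ie^{Ka_i-I_i}\ge1$, where the sum is over all lists. By (3), $\sum\prod_ie^{a_i-(3d+1)K}<1$ once $K$ is large in terms of $R$. So some list satisfies
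$$\bar I\le(K-1)\bar a+(3d+1)K,\tag{6}$$
where a bar denotes the average over $i$. Fix this list.

Lemma 7 gives
$$I_i\ge\theta K\big(a_i+c_1\|x_i-x_{i-1}\|/s\big)-CK.$$
For $i<n$, either $a_i\ge R$ or $\|x_i-x_{i-1}\|\ge(R-2)s$. Using also $I_i\ge0$, we get in every case
$$I_i\ge\tfrac12\theta K\big(a_i+c_1R\,\mathbf 1_{i<n}\big)-CK.$$
Average this and compare with (6) to obtain
$$(K-1-\theta K/2)\,\bar a\ge K(\theta c_1R/4-C).$$
Fix $R$ large enough that this forces $\bar a\ge2A'+2$. Then (6) also gives $\bar I\le CK$.

Put $y_i=x_i-x_{i-1}+2w$ and $b_i=a_i-1-2A'$. By (4),
$$\mathbb P(L(0,y_i)\le-b_is)\ge\tfrac12e^{-I_i}.$$
Here $\|y_i\|\le Cs$, $b_i\le C$ and $\bar b\ge1$. The average $\bar y=Mx_*/n+2w$ is within distance $C$ of $\bar uz_k$ for some $\bar u\in[0,Cs]$.

By Carathéodory's theorem, $(\bar y,\bar b,\bar I)$ is a convex combination of $d+3$ of the triples $(y_i,b_i,I_i)$, with weights $\alpha_i$. For a fixed integer $p$, concatenate $\lfloor p\alpha_i\rfloor$ copies of each corresponding passage. Harris's inequality gives a lattice point $y'$ with
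$$\|y'-p\bar uz_k\|\le C_*s,\qquad \mathbb P\big(L(0,y')\le-(p-C_*)s\big)\ge e^{-CpK}.$$
Here $C_*$ does not depend on $p$, provided $K$ is large in terms of $p$.

Set $u=(C_*+1)s$ and $u_*=p\bar u+2u$. For $y$ as in the statement, $\|y-y'-2uz_k\|\le u$. By $(\mathrm M_k)$ and (1), $L(y',y)\le2Au+s$ with probability at least $\frac12$.

Fix $p\ge C_*+2A(C_*+1)+2$. Harris's inequality then gives $\mathbb P(L(0,y)\le-s)\ge e^{-CK}$. Finally, Lemma 7 with a large constant confines the path to $B_k(0,Cs)$, outside an event of at most half this probability. ∎

## 5. The main step

Call $k$ a *record* if $e^{Kk}\delta_k\ge e^{Kj}\delta_j$ for all $j\le k$. Then $0$ is a record, and $\delta_k>0$ at every record. For a record $k$, the sequence
$$\epsilon_j=\min\{\delta_0,\,e^{K(k-j)}\delta_k\}\tag{7}$$
is a ladder for $0\le j\le k$, with $\epsilon_k=\delta_k$. If there is no record in $(k,k+m]$, it is a ladder for $0\le j\le k+m$.

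**Proposition 9.** *There is an integer $m$ such that, for all large $K$, every record $k$ is followed by another record in $(k,k+m]$.*

### 5.1 Bounded sequences have few jumps

Let $N=3\cdot2^\nu$ and $\psi:\{0,\dots,N-1\}\to\mathbb Z$. For $2^\nu\le i<2^{\nu+1}$ and $0\le l\le\nu$, put
$$M_l^-(i)=\max_{i-2^l\le j<i}\psi(j),\qquad M_l^+(i)=\max_{i<j\le i+2^l}\psi(j).$$
Call $i$ a *jump* if $M_l^-(i)\ne M_l^+(i)$ for at least $\nu/2$ values of $l<\nu$.

**Lemma 10.** *If $\psi$ takes at most $n$ values, it has at most $2(2\nu+4)^{2n}2^{\nu/2}$ jumps.*

*Proof.* The *type* of $i$ is the pair of nondecreasing sequences $(M_l^\pm(i))_{l\le\nu}$. There are at most $(\nu+2)^{2n}$ types.

Fix the type of a jump. Call $l<\nu$ *forbidden* if
$$M_{l+1}^-=M_l^-\ne M_l^+=M_{l+1}^+.$$
At least $\nu/2-2n$ values of $l$ are forbidden.

Suppose $i<i'$ both have this type and $2^l<i'-i\le2^{l+1}$. Then
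$$(i,i+2^l]\subset[i'-2^{l+1},i'),\qquad[i'-2^l,i')\subset(i,i+2^{l+1}].$$
Hence $M_l^+\le M_{l+1}^-$ and $M_l^-\le M_{l+1}^+$, so $l$ is not forbidden.

Let $n_l$ be the largest size of a set of points of this type with diameter at most $2^l$. Then $n_0\le2$ and $n_{l+1}\le2n_l$. We have just shown that $n_{l+1}=n_l$ when $l$ is forbidden. So $n_\nu\le2^{1+\nu/2+2n}$. Sum over types. ∎

### 5.2 Funnels

Suppose that $k$ is a record and there is none in $(k,k+m]$, where $m\ge2$. Use the ladder (7). For the rest of Section 5, write
$$s=s_k,\quad \|\cdot\|=\|\cdot\|_{k+1},\quad B=B_{k+1},\quad \ell=\ell_{k+m},\quad L=L_\ell,\quad H=s/\epsilon_{k+1}\ge e^Ks.$$
On any path, $L$ and $L_{k+1}$ differ by at most the norm of its displacement. Also $|\ell(y)|\le H\|y\|/s$. Let $\mathbf e$ be a unit lattice vector maximizing $\ell$. Since $\ell(z)\ge\frac12$, we have $c\le\ell(\mathbf e)\le C$.

**No constant in this subsection depends on $m$.** The notation $o(1)$ refers to $K\to\infty$.

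First we chain shortcuts. For $y=[u_*z_k]$, both $(\ell_k-\ell)(y)$ and $\|y\|$ are at most $e^{-K}u_*+C=o(s)$. Concatenate $2j$ translates of the shortcut in Proposition 8, using Harris's inequality. This gives constants $r_0,C$ such that, for each fixed $j\geq1$ and all large $K$,
$$\mathbb P\big(\text{some path in }B(0,r_0s)\text{ has }L\le-js\big)\ge e^{-CjK}.\tag{8}$$
The radius $r_0s$ does not grow with $j$.

Put $r_1=r_0+21$ and $v=[4r_1sz_{k+1}]$, so that $2r_1H\le\ell(v)\le5r_1H$. A *module* is a pair of lattice points $(a,a')$ with $\|a'-a-2v\|\le s$. To it we attach:

- the *core* $D=B(a+v,r_0s)$, and the set $E$ of edges inside $D$;
- the *slab* $S$, consisting of the edges having an endpoint in $\{\ell(a+\mathbf e)\le\ell\le\ell(a'-\mathbf e)\}$;
- the minimum $U$ of the losses of paths in $S$ with both endpoints in $D$.

On $B(a+v,(r_0+20)s)$, and in particular on $D$, we have
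$$\ell(a)+H\le\ell\le\ell(a')-H.\tag{9}$$

For an integer $b\ge2$, call the module *connected* if, for every $x\in D$, there are paths in $S$ from $a$ to $x$ and from $x$ to $a'$, each of loss at most $bs/8$.

**Lemma 11.** *For a suitable constant $b$, a module is connected with probability $1-o(1)$, and $\mathbb P(U\le-bs)\le e^{-2K}$.*

*Proof.* The bound on $U$ follows from Lemma 7.

Fix any ball of radius $Cs$. With probability $1-o(1)$, every path of loss at most $Cs$ from a point $x$ to a point $y$ of this ball lies in
$$\{\ell(x)-C's\le\ell\le\ell(y)+C's\}.\tag{10}$$
Indeed, Lemma 7 confines the path to a ball of radius $O(s)$, and bounds the losses of its initial and final segments below by $-O(s)$. These losses are then also at most $O(s)$. Since $T\ge0$, (10) follows.

Cover $D$ by boundedly many cells of level $k+1$ centred in $D$. For one such cell, with centre $x_0$, put $x^\pm=x_0\pm w_{k+1}$. Let $n=\lceil C''s\rceil$. For $x$ in the cell, use the routes
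$$a\to a+n\mathbf e\to x^-+n\mathbf e\to x^-\to x,\qquad x\to x^+\to x^+-n\mathbf e\to a'-n\mathbf e\to a'.$$
Take the steps $\pm n\mathbf e$ along straight segments and the other steps along geodesics.

The vectors $x^--a$ and $a'-x^+$ satisfy the hypothesis of $(\mathrm M_{k+1})$ with $u=2r_1s$. By (1) and Lemma 5, with probability $1-o(1)$ all the geodesic steps have loss at most $Cs$ and satisfy (10). By translation invariance, these constants do not depend on $n$.

Now choose $C''$ large. By (9) and (10), both routes lie in $S$. By the law of large numbers, the straight segments have loss at most $Cn$ with probability $1-o(1)$. ∎

Call a module a *funnel* if:

1. it is connected;
2. $U\le-20bs$;
3. any two paths in $S$ with endpoints in $D$ and loss at most $U+20bs$ share an edge of $E$.

Let $\mathcal F$ be generated by the weights in $S\setminus E$.

**Lemma 12.** *There is a constant $C_1\ge1$ such that $\mathbb P(\text{funnel}\mid\mathcal F)\ge e^{-C_1K}$ with probability $1-o(1)$.*

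*Proof.* Put $P_j=\mathbb P(U\le-20bjs\mid\mathcal F)$. By Lemma 11 and Markov's inequality, with probability $1-o(1)$ we have
$$\mathbb P(\text{connected}\mid\mathcal F)\ge\tfrac12,\qquad P_1\le e^{-K}.$$
The event in (8), translated to $D$, depends only on $E$. So $P_j\ge e^{-CjK}$ for each fixed $j$ and large $K$.

Fix $j_0$ with $(3/2)^{j_0-1}>Cj_0$. Then some $\mathcal F$-measurable $j<j_0$ satisfies $P_{j+1}\ge P_j^{3/2}$.

By Harris's inequality, with conditional probability at least $P_{j+1}/2$ the module is connected and $U\le-20b(j+1)s$. If it is then not a funnel, two paths of loss at most $-20bjs$ are disjoint within $E$. By BK, this has conditional probability at most $P_j^2$. Therefore
$$\mathbb P(\text{funnel}\mid\mathcal F)\ge\tfrac12P_{j+1}-P_j^2\ge\big(\tfrac12-e^{-K/2}\big)P_{j+1}\ge e^{-C_1K}.\qquad∎$$

### 5.3 A long optimal path

Now fix $m=\lceil8C_1\rceil+2$. Choose $\nu$ with $2^\nu\le e^{(m-1)K}<2^{\nu+1}$, and put $N=3\cdot2^\nu$ and $\xi_i=8i\,\ell(v)$. *Slot $i$* is the region $\{\xi_i\le\ell<\xi_{i+1}\}$, and the *target* is $\{\ell\ge\xi_N\}$.

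Let $\Gamma$ be the path of least loss from $0$ to the target, and let $W=L(\Gamma)$. This path exists by Lemma 7 and is almost surely unique.

**Lemma 13.** *There is an integer $\Lambda$, independent of $K$, such that the following event $\mathcal G$ has probability at least $1-e^{-4C_1K}$:*

- *every subpath of $\Gamma$ has $|L|\le\Lambda s$;*
- *$T(x,y)\ge c_1\|y-x\|-\Lambda s$ for all $x,y\in\Gamma$.*

*Proof.* Constants may now depend on $m$. Each bound below fails with probability at most $e^{-5C_1K}$ if its constant is large enough.

Since $\xi_N\le Cs/\epsilon_{k+m}$, the target contains $[2uz_{k+m}]$ for some $u\in[s_{k+m},Cs]$. So $(\mathrm M_{k+m})$ and (1) give $W\le Cs$.

Apply Lemma 7 at level $k+m$ three times, with increasing constants. The first application puts the endpoint of $\Gamma$ in $B_{k+m}(0,Cs)$. The second puts all of $\Gamma$ in such a ball. The third shows that every subpath has loss at least $-Cs$. Since $W\le Cs$, every subpath also has loss at most $Cs$.

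Finally, $\Gamma\subset B(0,Ce^{mK}s)$ by Lemma 4(b). Apply Lemma 7 at level $k+1$ to this ball, and use $2T(x,y)=L_{k+1}(x,y)+L_{k+1}(y,x)$. ∎

On $\mathcal G$, the path barely backtracks:
$$\text{if $x$ precedes $y$ on $\Gamma$, then }\ \ell(x)-\ell(y)\le\Lambda s<H/2.\tag{11}$$
Define the *profile* of $\Gamma$ by
$$\psi(i)=\big\lfloor\max\{L(\Gamma[0,x])/s:\ x\in\Gamma\text{ in slot }i\}\big\rfloor,\qquad0\le i<N.$$
On $\mathcal G$ it takes at most $2\Lambda+1$ values. We will prove that
$$\mathbb P(\mathcal G\text{ holds and $i$ is a jump of }\psi)\ge e^{-4C_1K}\qquad\text{for }2^\nu\le i<2^{\nu+1}.\tag{12}$$

This implies Proposition 9. Indeed, summing (12) over $i$ and using Lemma 10 gives
$$2^{\nu/2}e^{-4C_1K}\le2(2\nu+4)^{4\Lambda+2}.$$
The left side is at least $\frac12e^{K/2}$, while the right side is polynomial in $K$. This is impossible for large $K$.

### 5.4 Making room in a slot

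Fix $i$ as in (12). We first show that, with probability bounded below, slot $i$ can be crossed in direction $z$ almost optimally.

Let $Y$ be a maximal $s$-separated subset of
$$\{y\in\mathbb Z^d:\ \|y\|\le3\Lambda s/c_1,\ \ 0<\ell(y)<2\ell(\mathbf e)\}.$$
Then $|Y|\le J:=(6\Lambda/c_1+1)^d$.

Put $F(t)=\mathbb P(W\le t)$. By Lemma 13, $F(\Lambda s)\ge\frac12$ and $F(-(\Lambda+1)s)=o(1)$. So there is a largest multiple $t$ of $s$ in $[-\Lambda s,\Lambda s]$ for which $F(t-s)\le F(t)/(4J)$. By maximality, $F(t)\ge\frac12(4J)^{-2\Lambda}$.

For $y\in Y$ and $o\in\mathbb Z^d$ with $\ell(o)\ge0$, let $\mathcal V(y,o)$ be the event that there are paths $\pi,\pi'$ such that:

- $\pi$ runs inside $\{\ell<\xi_i\}$ from $0$ to a point $q$ with $\ell(q+\mathbf e)\ge\xi_i$;
- $\pi'$ runs inside $\{\ell\ge\xi_i+\ell(o)\}$ to the target, from a point $q'$ with $\ell(q'-\mathbf e)<\xi_i+\ell(o)$;
- $\|q'-q-y-o\|\le s$ and $L(\pi)+L(\pi')\le t+s$.

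On $\mathcal G\cap\{W\le t\}$, some $\mathcal V(y,0)$ occurs. To see this, let $\pi$ be the part of $\Gamma$ before its first visit to $\{\ell\ge\xi_i\}$, and $\pi'$ the part after its last visit to $\{\ell<\xi_i\}$. Then $0<\ell(q'-q)<2\ell(\mathbf e)$, so the discarded middle part has loss at least $-s$. The two bounds defining $\mathcal G$ give $\|q'-q\|\le3\Lambda s/c_1$.

Hence some $y\in Y$ has $\mathbb P(\mathcal V(y,0))\ge F(t)/(2J)$. Put $o=8v-y$ and $\mathcal V=\mathcal V(y,o)$.

The weights in the two half-spaces are independent, and translation by $o$ maps the target into itself. Translating the right half-space therefore shows that $\mathbb P(\mathcal V)\ge\mathbb P(\mathcal V(y,0))$. Consequently,
$$\mathbb P(\mathcal V,\ W>t-s)\ge\frac{F(t)}{2J}-F(t-s)\ge c_*:=\tfrac12(4J)^{-2\Lambda-1}.\tag{13}$$
The constant $c_*$ does not depend on $K$.

### 5.5 Creating a jump: proof of (12)

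Sample an environment $\omega^0$. On $\mathcal V$, choose $\pi,\pi'$ as functions of the weights in the two half-spaces. Put $\alpha=L(\pi)$ and $\beta=L(\pi')$. The points
$$q,\quad q+2v,\quad q+4v,\quad q+6v,\quad q'$$
define four modules, with cores $D_r$, edge sets $E_r$ and slabs $S_r$. The four slabs are disjoint and contain no edge inside either half-space. So, given the half-spaces, their weights are i.i.d.

Obtain $\omega$ from $\omega^0$ by resampling $E_1\cup E_3$. Obtain $\omega'$ from $\omega$ by resampling $E_2$. Off $\mathcal V$, change nothing. Both $\omega$ and $\omega'$ have the original law.

Let $\mathcal E$ be the event that:

- in $\omega^0$, the event in (13) holds and all four modules are connected;
- modules 1 and 3 are funnels in $\omega$, and module 2 is a funnel in $\omega'$;
- both $\omega$ and $\omega'$ belong to $\mathcal G$.

By (13) and Lemmas 11–13,
$$\mathbb P(\mathcal E)\ge(c_*-o(1))e^{-3C_1K}-2e^{-4C_1K}\ge2e^{-4C_1K}.$$
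It thus suffices to show that, on $\mathcal E$, the index $i$ is a jump in $\omega$ or in $\omega'$.

**Both optimal paths use their funnels.** On $\mathcal E$, all four modules are connected in all three environments. So any forward connection between points of two of the sets $\{q\},D_1,D_2,D_3,\{q'\}$ can be made with loss at most $bs$.

We also have $W(\omega^0)\ge\alpha+\beta-2s\ge\alpha+\beta-bs$. Any path in the table below can be completed to a path from $0$ to the target, using these connections and $\pi,\pi'$. This gives the following lower bounds in $\omega^0$, where $D_*=D_1\cup D_2\cup D_3$.

| Path | Loss at least |
|---|---|
| from $0$ to the target | $\alpha+\beta-bs$ |
| from $0$ to $D_*$ | $\alpha-2bs$ |
| from $D_*$ to the target | $\beta-2bs$ |
| from $D_*$ to $D_*$ | $-3bs$ |

Now work either in $\omega$ with $\mathcal R=\{1,3\}$, or in $\omega'$ with $\mathcal R=\{1,2,3\}$. In each case, the modules in $\mathcal R$ are funnels. Joining $\pi$, the paths attaining $U_r$, and $\pi'$ gives
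$$W\le\alpha+\beta+\sum_{r\in\mathcal R}U_r+4bs.\tag{14}$$

Let $\mathcal R'\subset\mathcal R$ index the cores that the optimal path visits. For $r\in\mathcal R'$, let $\Gamma_r$ be its part between the first and last visits to $D_r$. By (9) and (11), $\Gamma_r$ lies in $S_r$, and these parts occur in increasing order of $r$.

The remaining parts use no resampled edge, so the table applies to them. Hence
$$W\ge\alpha+\beta+\sum_{r\in\mathcal R'}L(\Gamma_r)-10bs.\tag{15}$$
Comparing (14) and (15),
$$\sum_{r\in\mathcal R'}\big(L(\Gamma_r)-U_r\big)+\sum_{r\in\mathcal R\setminus\mathcal R'}(-U_r)\le14bs.$$
Every term is nonnegative, and $-U_r\ge20bs$. Therefore $\mathcal R'=\mathcal R$, and $L(\Gamma_r)\le U_r+14bs$ for each $r\in\mathcal R$.

The values $U_1,U_3$ are the same in $\omega$ and $\omega'$. So (14) for $\omega'$ and (15) for $\omega$ give
$$W(\omega')\le W(\omega)-6bs.\tag{16}$$

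**The optimal paths agree outside the slot.** Call them $\Gamma$ and $\Gamma'$. By the funnel property, they share a vertex $x_1\in D_1$ and a vertex $x_3\in D_3$.

By (11), their parts before $x_1$ avoid $E_2$, so each has the same loss in both environments. Each is also optimal in its own environment. Their losses are therefore equal, and the two parts coincide. The same argument shows that the parts after $x_3$ coincide.

By (9) and (11), all visits to earlier slots occur before $x_1$, and all visits to later slots occur after $x_3$. After $x_3$, the running losses differ by exactly $W(\omega')-W(\omega)$. By (16), the two profiles satisfy
$$\psi'(j)=\psi(j)\quad(j<i),\qquad \psi'(j)\le\psi(j)-1\quad(j>i).$$
So for every $l$, the difference $M_l^+(i)-M_l^-(i)$ is nonzero for at least one of the two profiles. Hence $i$ is a jump of at least one of them. This proves (12) and Proposition 9. ∎

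## 6. Proofs of the theorems

Fix $K$ large enough for all the results above. Constants may now depend on $K$. Put
$$\eta=\frac{\log2}{K+\log2},\qquad n_k=s_k/\delta_k\quad\text{for records }k.$$
The numbers $n_k$ increase to infinity, and $n_0\le C$. For records $k\le k'$,
$$n_{k'}/n_k\le(2e^K)^{k'-k}=(s_{k'}/s_k)^{1/\eta}.\tag{17}$$
By Proposition 9, consecutive records have $n_{k'}/n_k\le C$.

Given $x$, take $z=x/g(x)$. Let $C_0$ be a large constant, and let $k$ be any record with $g(x)\ge C_0n_k$. Use the ladder (7) up to level $k$.

Put $p=\lfloor g(x)\delta_k/u_*\rfloor$. Each increment $[jx/p]-[(j-1)x/p]$ is within $\|\cdot\|_k$-distance $s_k$ of $u_*z_k$. Proposition 8, Harris's inequality and $\ell_k\le g$ give
$$\mathbb P\big(T(0,x)\le g(x)-ps_k\big)\ge e^{-Cp},\qquad1\le p\asymp g(x)/n_k.\tag{18}$$

For $|x|$ large, now let $k$ be the largest such record, and write $s=s(x)=s_k$. Then $g(x)\asymp n_k$, and $x=2uz_k$ with $s\le u\le Cs$. By (17),
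$$s(x)\ge c|x|^\eta,\qquad s(nx)\ge cn^\eta s(x).\tag{19}$$
Proposition 6 gives $0\le(g-\ell_k)(x)\le\rho_k(x)\le Cs$. Let $\Gamma_{0x}$ be the geodesic from $0$ to $x$. By (1) and Lemma 7,
$$\mathbb P\big(|T(0,x)-g(x)|\ge ts\big)\le Ce^{-ct},\qquad \mathbb P\big(\Gamma_{0x}\not\subset B_k(0,ts)\big)\le Ce^{-ct}.\tag{20}$$

**Theorem 1, parts (a) and (d), and the upper bound in (b).** By (18), $\mathbb P(T(0,x)\le g(x)-s)\ge c$. Since $h(x)\ge g(x)$, Cauchy–Schwarz and (20) also give $\mathbb P(T(0,x)\ge g(x)-s/2)\ge c$.

Thus no interval shorter than $s/2$ has probability greater than $1-c$. Together with (20), this shows that $\sigma(x)\asymp s(x)$. The claims now follow from (19) and (20).

**Part (c).** Lemma 3 gives $g-g_{3\lambda}\ge2(g-g_\lambda)$ for small $\lambda$. Hence $\delta_{j-2}\ge2\delta_j$ for $j\ge C$.

Fix an integer $r$. For $|x|$ large, choose a record $k'\in[k-2r-m,\,k-2r]$. In (18) at level $k'$, the number $p$ is bounded in terms of $r$, by (17). Meanwhile
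$$ps_{k'}\ge c\,g(x)\delta_{k'}\ge c2^rs.$$
Choose $r$ large in terms of $t$.

**Part (e).** Suppose $\|y\|_k\le\min(s,\sigma(x))$. By Lemma 4(c), $g(x\pm y)=\ell^\pm(x\pm y)$ for some $\ell^\pm\in\mathcal C_k$. So
$$g(x+y)+g(x-y)\le2g(x)+\|y\|_k\le2g(x)+\sigma(x).$$
Now use the second bound in (20).

**The lower bound in (b).** We compare two parallel routes. Let $n$ be large and $R=n^{1/5}$. Put
$$X_j=T(jx,(j+1)x)-h(x),\qquad \Sigma=\sum_{j=0}^{n-1}X_j.$$
By Harris's inequality, $\mathbb E\Sigma^2\ge cns^2$.

Let $\tilde X_j$ be the conditional expectation of $X_j$ given the weights in $B_k(jx,Rs)$, and let $\tilde\Sigma=\sum_j\tilde X_j$. Resampling outside this ball changes $X_j$ only if the old or the new geodesic leaves it. So (20) gives $\mathbb E(X_j-\tilde X_j)^2\le Ce^{-cR}s^2$.

The sequence $(\tilde X_j)$ has dependence range at most $CR$. For large $n$, we therefore have
$$\mathbb E\tilde\Sigma^2\ge cns^2,\qquad \mathbb E\tilde\Sigma^4\le Cn^2R^2s^4.$$
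Hölder's inequality gives $\mathbb E|\tilde\Sigma|\ge c\sqrt n\,s/R$.

Since $d\ge2$, there is $o\in B_k(0,4Rs)$ at $\|\cdot\|_k$-distance more than $2Rs$ from the line $\mathbb Rx$. Let $\Sigma'$ and $\tilde\Sigma'$ be the corresponding sums translated by $o$. Then $\tilde\Sigma$ and $\tilde\Sigma'$ are independent and centred. Hence
$$\mathbb E\min(\Sigma,\Sigma')=-\tfrac12\mathbb E|\Sigma-\Sigma'|\le-c\sqrt n\,s/R.$$

Put $n'=\lceil8R\rceil$. Travel from $-n'x$ to $(n+n')x$ along the better of the two routes. By $(\mathrm M_k)$ and (1), each of the four possible end connections has $\mathbb E|L_k|\le CRs$. It follows that
$$(n+2n')g(x)\le nh(x)+2n'g(x)-c\sqrt n\,s/R+CRs.$$
Since $\sqrt n/R=n^{3/10}$ and $R=n^{1/5}$, a large fixed $n$ gives $h(x)-g(x)\ge cs$. ∎
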